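\documentclass[12pt]{article}
\usepackage{latexsym,amsthm,amsfonts,amsmath,amssymb}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}

\newcommand\Z{\ensuremath{\mathbb{Z}}}
\newcommand\R{\ensuremath{\mathbb{R}}}
\newcommand\E{\ensuremath{\mathbb{E}}}
\renewcommand\P{\ensuremath{\mathbb{P}}}
\newcommand\eps{\varepsilon}

\title{The Maximum of a Random Height Function via Isoperimetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove in every dimension $d\geq3$ that a uniform graph homomorphism from
$\Z^d$ to $\Z$, with zero boundary values, exceeds height $t$ at a given vertex
with probability at most $Ce^{-ct^d}$. The exponent is optimal. It follows that
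the maximum in a box of side $n$ has order $(\log n)^{1/d}$, and likewise for
integer-valued Lipschitz functions. This was known only in sufficiently high
dimension. We end with a conjecture.
\end{abstract}

\section{Introduction}

A \emph{height function} is a map $h:\Z^d\to\Z$ which changes by exactly one
along every edge. Uniformly chosen height functions describe proper
$3$-colourings and, in the plane, square ice; see \cite{BHM}, \cite{Pe},
\cite{CPST} for background. How high does such a function get in a box of side
$n$ with zero boundary values? Benjamini, Yadin and Yehudayoff \cite{BYY} gave
the lower bound $c(\log n)^{1/d}$. Peled \cite{Pe} matched it for sufficiently
large $d$ by a Peierls argument (see also \cite{GKRS}), and left open how low the
dimension may be. For $d=2$ the heights are not tight \cite{CPST}. For general
$d\geq3$ the same paper records as a conjecture even the much weaker statement
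that the variance is bounded. Here we obtain Peled's upper bound for all
$d\geq3$, together with the optimal tail at a single vertex.

Our last step parallels the resistance bound of Benjamini and Kozma \cite{BK}. They
apply an isoperimetric inequality to the level sets of a voltage, deduce from a
bound on the current that the voltage drops little while the volume doubles, and
sum over the doublings. Magazinov and Peled \cite{MP} adapted this to
non-quadratic energies and obtained tails $e^{-ct^d}$ for certain real-valued
surfaces with uniformly convex potential. In the next section we form a similar sum
with block averages of $h$ as the voltage.

In our model all configurations have the same weight, so there is no energy to
control the current. Section~\ref{current} supplies that control. Its main step
folds any local rise of the surface, by repeated reflections, into a closed
bubble, whose probability can be estimated. A variance bound appears on the way,
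but it is only an input: combined with log-concavity it would give no more than
an exponential tail and a maximum $O(\log n)$. The maximum is treated in
section~\ref{app}.

\section{A tail bound}\label{bound}

Throughout, $d\geq3$. A vertex is \emph{even} if its coordinates have an even
sum, and height functions are required to be even at even vertices. For a finite
set $\Lambda$ of even vertices, $\mu_\Lambda$ is the uniform measure on the
height functions that vanish at every even vertex outside $\Lambda$. We call
these vertices \emph{pinned}. Odd vertices with no neighbour in $\Lambda$ carry
independent signs. We use one symbol for a measure and its expectation, and write
$f_B$ for the average of $f$ over $B$. Cubes are subsets of $\Z^d$. Constants
$c,C>0$ depend only on $d$.

\begin{theo}\label{main}
For every finite $\Lambda$, every vertex $x$ and every $t\geq0$,
\[
\mu_\Lambda(|h(x)|\geq t)\leq Ce^{-ct^d}.
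\]
\end{theo}

A pyramid shows that the exponent is right. Let $x$ and $t>0$ be even, and let
$\Lambda$ consist of the even vertices at distance less than $t$ from $x$. There
are at most $2^{(2t)^d}$ configurations on the ball $|y-x|_1<t$, and one of them
is $t-|y-x|_1$. Hence
\begin{equation}\label{pyramid}
\mu_\Lambda(|h(x)|\geq t)\geq2^{-(2t)^d}.
\end{equation}
By (M2) below this persists in every larger domain.

To see what must be excluded, let the surface climb to height $t$ with slope $t/R$
across a box of side $R\gg t$. If slope $s$ had price $s^p$ per vertex, the total
would be $t^pR^{d-p}$. So the pyramid is the cheapest strategy only if gentle
slopes are expensive enough, roughly $p<d$. Part (c) of proposition~\ref{input}
is the rigorous statement which plays this role.

We begin with the level set estimate. For a function $f$ on a finite connected
graph $G$, define the \emph{total current} $I(f)$ as the sum of $|f(v)-f(v')|$
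over the edges. Let $\partial A$ be the set of edges leaving $A$.

\begin{lemm}\label{level}
For every nonempty set of vertices $B$,
\[
|f_B-f_G|\leq\frac{2I(f)}{|B|}\ \max_{0<|A|\leq|G|/2}\frac{|A|}{|\partial A|}.
\]
\end{lemm}

\begin{proof}
Let $m$ be a median of $f$ and let $\Phi$ be the maximum above. The level sets
$\{f>s\}$, $s>m$, and $\{f<s\}$, $s<m$, contain at most half the vertices.
Therefore
\[
\sum_v|f(v)-m|=\int_m^\infty|\{f>s\}|\,ds+\int_{-\infty}^m|\{f<s\}|\,ds
\leq\Phi\int_\R|\partial\{f>s\}|\,ds=\Phi I(f).
\]
Both $|f_B-m|$ and $|f_G-m|$ are at most $1/|B|$ times this sum.
\end{proof}

Tile $[0,nw)^d$ by $n^d$ translates of $[0,w)^d$. These blocks form a copy of the
grid $\{1,\dots,n\}^d$. Let $I(w,n)$ be the total current of the function that
assigns to each block the average of $h$ over it. The following is proved in
section~\ref{current}.

\begin{prop}\label{input}
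(a) As $\Lambda$ exhausts the even vertices, $\mu_\Lambda$ converges to a measure
$\mu$ invariant under even translations. The law of $|h|$ under $\mu$
stochastically dominates its law under each $\mu_\Lambda$.

(b) If $w$ is a power of two then $\mu(|h_{[0,w)^d}|>C)\leq Ce^{-cw^{1/6}}$.

(c) For every $\eps>0$ there is $w_*$ such that for all powers of two
$w\geq w_*$ and all $n\geq1$,
\[
\mu\big(I(w,n)>w^\eps n^d\big)\leq2\exp(-n^dw^{1/24}).
\]
\end{prop}

\begin{proof}[Proof of theorem~\ref{main}]
Put $\eta=1/(48d)$ and $\eps=\eta/4$, and fix $j_0$ with $2^{j_0}\geq w_*$. Let
$\tau$ be a large power of two and $J=6d\log_2\tau$. For $j_0\leq j\leq J$ set
\[
Q_j=[0,2^j\tau)^d,\qquad n_j=2^{-\lfloor\eta j\rfloor}\tau,\qquad
w_j=2^{j+\lfloor\eta j\rfloor}.
\]
Thus $Q_j$ consists of $n_j^d$ blocks of side $w_j$. We have $2^j\leq w_j\leq4^j$,
and $n_j\geq\tau^{7/8}$ is even.

By (c), the bound $I(w_j,n_j)\leq w_j^\eps n_j^d$ fails with probability at most
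$2\exp(-2^{j/48}\tau^d)$. So it holds for all $j_0<j\leq J$ outside an event of
probability $Ce^{-\tau^d}$. In the grid $\{1,\dots,n\}^d$, a set with at most
half the vertices satisfies $|\partial A|\geq|A|^{1-1/d}\geq|A|/n$, see \cite{BL}.
Apply lemma~\ref{level} to the blocks of $Q_j$, with $B$ the blocks lying in
$Q_{j-1}$. This gives
\[
|h_{Q_{j-1}}-h_{Q_j}|\leq2^{d+1}n_jw_j^\eps\leq2^{d+2}\,2^{-\eta j/2}\,\tau .
\]
Summing over $j$ we get $|h_{Q_{j_0}}-h_{Q_J}|\leq C\tau$.

At the small end, $|h(0)-h_{Q_{j_0}}|\leq d2^{j_0}\tau$ for every height
function. At the large end, $Q_J$ has side at least $\tau^{6d}$, so by (b) we
have $|h_{Q_J}|\leq C$ outside an event of probability $Ce^{-c\tau^d}$. Altogether
\[
\mu(|h(0)|>C\tau)\leq Ce^{-c\tau^d}.
\]
By (a) the same bound holds for every $\mu_\Lambda$ at every even vertex. An odd
vertex differs by one from its neighbours.
\end{proof}

\section{A current bound}\label{current}

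\subsection{Monotonicity and mirrors}

For $N\in\{2,4,\dots\}\cup\{\infty\}$ let $\mu_\Lambda^N$ be $\mu_\Lambda$
conditioned on $|h|\leq N$ everywhere. We use two facts which go back to
\cite{BHM}.

\begin{itemize}
\item[(M1)] The uniform measure on the extensions of given boundary values to a
finite set increases stochastically with those values.
\item[(M2)] The law of $|h|$ under $\mu^N_\Lambda$ increases stochastically with
$\Lambda$ and with $N$.
\end{itemize}

The first holds because height functions are closed under pointwise maximum and
minimum. For the second, note that a nonnegative height function $g$ has weight
$2^{k(g)}$ as a value of $|h|$. Here $k(g)$ counts the components of the graph on
the odd neighbours of $\Lambda$ in which each $x\in\Lambda$ with $g(x)>0$ joins
its neighbours together. The number of components is a supermodular function of
the edge set, so the FKG lattice condition holds. Shrinking $\Lambda$ or $N$
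amounts to conditioning on a decreasing event, and (M2) follows.

For $N<\infty$ this defines $\mu^N_\Lambda$ for infinite $\Lambda$ too, as in
\cite[section 2]{CPST}. Couple the absolute values monotonically along an
exhaustion. Attach independent fair signs to the vertices, and give each component
of $\{h\neq0\}$ the sign of its first vertex in a fixed enumeration. Then each
$h(x)$ stabilizes. The limit law does not depend on the exhaustion, so it inherits
the parity preserving symmetries of $\Lambda$, and it is continuous along
increasing sequences of sets $\Lambda$. We write $\mu^N$ when $\Lambda$ is the set
of all even vertices. Once the heights are known to be tight, the same
construction with $N=\infty$ gives $\mu$. As a limit of the $\mu_\Lambda$, it has
the Gibbs property: given the heights outside a finite set, the heights inside
are a uniform extension.

A \emph{root} is a vector $\pm2e_i$ or $\pm e_i\pm e_j$, $i\neq j$. For a root
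$\alpha$ put $\ell(x)=2\langle x,\alpha\rangle/\langle\alpha,\alpha\rangle$. This
is an integer which changes by at most one along an edge. The \emph{mirror}
$H_n=\{\ell=n\}$, $n\in\Z$, has reflection
\[
\theta_n(x)=x-(\ell(x)-n)\alpha,
\]
a parity preserving automorphism of $\Z^d$. The product $\theta_{n'}\theta_n$ is
the translation by $(n'-n)\alpha$. Diagonal mirrors are known to constrain the
two-point function of spin systems, see \cite{ADC}, and they are essential in both
of the next two subsections.

\subsection{Averages over cubes}

Fix $N<\infty$, work under $\mu^N$, and put $X_x=|h(x)|$. For a finitely supported
function $a$ on the even vertices define
\[
J_\alpha(a)=\sum_xa(x)(X_{x+\alpha}-X_x).
\]

\begin{lemm}\label{moments}
For $p\geq2$ and every $i$, $\ \|J_{2e_i}(a)\|_p\leq2(4p)^d\|a\|_2$.
\end{lemm}

\begin{proof}
Fix a root $\alpha$ and let $a_n$ be the restriction of $a$ to $H_{n-1}$. We
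first show that
\begin{equation}\label{slice}
\|J_\alpha(a)\|_p\leq2p\Big(\sum_n\|J_\alpha(a_n)\|_p^2\Big)^{1/2}.
\end{equation}
The tool is the forward and backward martingale decomposition of \cite{LZ} and
\cite{NPSS}. It suffices to prove (\ref{slice}) under $\mu^N_\Lambda$, where
$\Lambda$ is the set of even vertices within a fixed distance of the line
$\R\alpha$, and then to let that distance grow. This measure is invariant under
every $\theta_n$. Each $H_n$ contains only finitely many vertices of $\Lambda$ or
adjacent to $\Lambda$. Hence the conditional independence of the two sides of
$H_n$ given the heights on $H_n$, which is clear for finite subsets of $\Lambda$,
passes to the limit.

Write $D_n=J_\alpha(a_n)=F_n-\theta_nF_n$, where $F_n=\sum a_n(x)X_{x+\alpha}$
depends on the heights on $H_{n+1}$. By symmetry $F_n$ and $\theta_nF_n$ have the
same conditional expectation $M_n$ given the heights on $H_n$. Then
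$U_n=F_n-M_n$ are martingale differences when the mirrors are exposed in
increasing order. Likewise $V_n=\theta_nF_n-M_n$ are martingale differences in
decreasing order, and $D_n=U_n-V_n$. Moreover $U_n$ and $-V_n$ are the conditional
expectations of $D_n$ given the heights on $\{\ell\geq n\}$ and on $\{\ell\leq n\}$
respectively. So their $L^p$ norms are at most $\|D_n\|_p$. Burkholder's
inequality \cite{Bu},
\[
\Big\|\sum U_n\Big\|_p\leq(p-1)\Big\|\Big(\sum U_n^2\Big)^{1/2}\Big\|_p,
\]
and the triangle inequality in $L^{p/2}$, applied to both sequences, give
(\ref{slice}).

Next we claim that if $a$ is supported on a translate of a coordinate subspace of
dimension $k\leq d-1$, then $\|J_\alpha(a)\|_p\leq2(4p)^k\|a\|_2$ for every root
$\alpha$. For $k=0$ this says $|X_{x+\alpha}-X_x|\leq2$. Let $k\geq1$, and call the
coordinates spanning the subspace \emph{free}. If exactly one nonzero coordinate
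of $\alpha$ is free, each $a_n$ is supported on a translate of a coordinate
subspace of dimension $k-1$. Then (\ref{slice}) gives the claim with a factor $2$
to spare. Otherwise write $\alpha=b+b'$ with $b,b'$ signed unit vectors. These are
both free or both not free. Choose a coordinate vector $e$ of the opposite kind,
which is possible as $1\leq k\leq d-1$. The roots $\alpha'=b+e$ and $\alpha''=b'-e$
fall under the first case, and
\[
J_\alpha(a)=J_{\alpha'}(a)+J_{\alpha''}(a(\cdot-\alpha')).
\]
This proves the claim. One more use of (\ref{slice}), with $\alpha=2e_i$, proves
the lemma.
\end{proof}

For a power of two $w\geq2$ let $\bar X_w$ be the average of $|h|$ over
$[0,w)^d\cap2\Z^d$.

\begin{lemm}\label{average}
We have $\sup_\Lambda\mu_\Lambda(|h(0)|)<\infty$. There are an even integer
$K_0\geq2$ and a constant $w_0$ such that for all finite $\Lambda$ and $w\geq w_0$,
\[
\mu_\Lambda(\bar X_w\geq K_0)\leq\tfrac12e^{-cw^{1/6}}.
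\]
\end{lemm}

\begin{proof}
Work under $\mu^N$ and put $m_N=\mu^N(X_0)$. Let $B$ be a finite set of even
vertices and let $x$ be even and far away. By (M2),
\[
\mu^N\big((N-X_0)(N-X_x)\big)\leq\mu^N_{B\cup(B+x)}\big((N-X_0)(N-X_x)\big)
=\mu^N_B(N-X_0)^2 .
\]
Letting $B$ grow, the covariance of $X_0$ and $X_x$ has nonpositive upper limit as
$x\to\infty$. Thus $\bar X_w\to m_N$ in $L^2$, and by boundedness in every $L^p$.

The variable $\bar X_{2w}$ is the mean of $2^d$ translates of $\bar X_w$. The
difference of two translates separated by $we_i$ telescopes to $J_{2e_i}(a)$, where
$|a|\leq(w/2)^{1-d}$ and $a$ is supported on at most $w^d$ points. So
lemma~\ref{moments} gives $\|\bar X_{2w}-\bar X_w\|_p\leq Cp^dw^{1-d/2}$. Since
$d\geq3$ we may sum over the doublings, and get
\begin{equation}\label{lp}
\|\bar X_w-m_N\|_p\leq Cp^dw^{1-d/2}.
\end{equation}

Taking $w=p=2$ shows that $\Var X_0\leq C$, so some value of $X_0$ has probability
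at least $c$. In finite volume, if $h(0)=k>0$, replace $h$ by $k-h$ on the
component of $0$ in $\{h>k/2\}$. This is an injection into the configurations with
$h(0)=0$, and it respects the bound $|h|\leq N$. Together with the symmetry
$h\to-h$ it gives $\mu^N(X_0=0)\geq c/2$. Hence $m_N^2\leq2\Var X_0/c\leq C$,
uniformly in $N$.

Choose $K_0\geq1+\sup_Nm_N$. As $d/6\leq d/2-1$, the right side of (\ref{lp}) is at
most $1/e$ for $p=cw^{1/6}$ with $c$ small. Markov's inequality now gives the bound
under $\mu^N$. For finite $\Lambda$ we have $\mu_\Lambda=\mu^N_\Lambda$ when $N$ is
large, so both assertions follow from (M2).
\end{proof}

This proves parts (a) and (b) of proposition~\ref{input}, since
$|h_{[0,w)^d}|\leq\bar X_w+d$. We also need a price which is linear in the height.
Let $D_k(w)$ be the event that every path from $[0,w)^d$ to a pinned vertex visits
a vertex with $h\geq k$.

\begin{lemm}\label{bubble}
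For finite $\Lambda$, powers of two $w\geq w_0$ and $K\geq K_0$,
\[
\mu_\Lambda(D_K(w))\leq\exp(-cKw^{1/6}).
\]
\end{lemm}

\begin{proof}
Let $O$ be the set of vertices joined to a pinned vertex by a path on which
$h<K_0$. Its complement is finite, and $D_{K_0}(w)$ says that $O$ misses $[0,w)^d$.
The vertices outside $O$ and adjacent to it have height $K_0$, so they are even.
Given $O$, the function $h-K_0$ off $O$ is therefore distributed as under
$\mu_{\Lambda'}$, where $\Lambda'$ consists of the even vertices neither in $O$ nor
adjacent to it. This law is symmetric under a change of sign. So given
$D_{K_0}(w)$ we have $\bar X_w\geq K_0$ with probability at least $\frac12$, and
lemma~\ref{average} yields $\mu_\Lambda(D_{K_0}(w))\leq e^{-cw^{1/6}}$.

For $k\geq1$, the event $D_{K_0+k}(w)$ implies $D_{K_0}(w)$, and it implies
$D_k(w)$ for the inner configuration. Indeed, a path from the cube to a vertex
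pinned in $\mu_{\Lambda'}$ can be stopped when it first reaches a neighbour of $O$
and then continued inside $O$. Iterating, the probability of $D_{jK_0}(w)$ is at
most $e^{-cjw^{1/6}}$.
\end{proof}

\subsection{Folding}

Let $\theta$ be the reflection in a mirror, and let $\Lambda$ be finite and
$\theta$-invariant. Given the heights on the mirror, the two sides are independent
and are mirror images in law. So $\mu_\Lambda(F\cdot\theta F)\geq0$ for every
bounded local $F$ depending on one closed side. This passes to $\mu$. By
Cauchy--Schwarz,
\begin{equation}\label{rp}
\mu(FG)^2\leq\mu(F\cdot\theta F)\,\mu(G\cdot\theta G)
\end{equation}
for bounded local $F$ and $G$ depending on opposite closed sides.

The next lemma is a form of the chessboard estimate of \cite{FILS}; for infinite
volume versions compare \cite{HP}. Fix a root $\alpha$ and integers $n$ and
$P\geq1$. Let $\sigma_j$ be the reflection in $H_{n+jP}$ and $T$ the translation by
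$P\alpha$.

\begin{lemm}\label{chess}
For $j$ in a finite interval, let $E_j$ be a local event depending on the slab
$n+jP\leq\ell\leq n+(j+1)P$. Suppose that for all $j$ and all $m\geq1$,
\[
\mu\Big(\bigcap_{i=0}^{m-1}T^i(E_j\cap\sigma_jE_j)\Big)\leq\rho_j^{2m}.
\]
Then $\mu(\bigcap_jE_j)\leq\prod_j\rho_j$.
\end{lemm}

\begin{proof}
For bounded local $Y$ depending on $\{\ell\geq n+jP\}$ put
$[Y]_j=\mu(Y\cdot\sigma_jY)^{1/2}$. By (\ref{rp}), $\mu(Y)\leq[Y]_j$. So it is enough
to prove $[1_{E_j}Y]_j\leq\rho_j[Y]_{j+1}$ for $Y\geq0$ depending on
$\{\ell\geq n+(j+1)P\}$, and we may take $j=0$. Let $W$ be the indicator of
$E_0\cap\sigma_0E_0$, and set
\[
b_m=\mu\big(\sigma_0Y\cdot W\cdot TW\cdots T^{m-1}W\cdot T^{m-1}Y\big).
\]
Then $b_0=[Y]_1^2$ and $b_1=[1_{E_0}Y]_0^2$. Inequality (\ref{rp}) for the
reflection $\sigma_{2m-1}$ gives $b_m^2\leq b_0b_{2m}$. Hence
$b_1\leq b_0^{1-1/m}b_m^{1/m}$ whenever $m$ is a power of two. Since
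$b_m\leq\|Y\|_\infty^2\rho_0^{2m}$, letting $m\to\infty$ gives $b_1\leq\rho_0^2b_0$.
\end{proof}

From now on $u$ and $w$ are powers of two, at least $2$. A \emph{$u$-cube} is a set
$y+[0,u]^d$ with $y\in u\Z^d$. Two $u$-cubes are \emph{aligned} if they differ by a
shift along a coordinate axis. The heights on a cube form an interval of integers,
and the \emph{gap} between two cubes is the distance between their intervals. For a
$w$-cube $B$ and $u\leq w$, let $G_u(B)$ be the largest gap between a $u$-cube in
$B$ and an aligned $u$-cube shifted by at most $w$. Put $K_1=K_0+2$, and increase
$w_0$ so that $w_0\geq9d$.

\begin{lemm}\label{gaps}
There is $c_0>0$ such that if $w\geq w_0$, $u\leq w$ and
$0\leq\lambda\leq c_0(u/w)^{2d}w^{1/6}$, then for every finite set $\mathcal B$ of
$w$-cubes,
\[
\mu\Big(\exp\Big(\lambda\sum_{B\in\mathcal B}G_u(B)\Big)\Big)
\leq\big(e^{K_1\lambda}w^3\big)^{|\mathcal B|}.
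\]
\end{lemm}

\begin{proof}
Let $P=8dw$. Consider nonempty sets $S,S'\subset[-2w,2w]^d$, a point $v\in P\Z^d$, a
residue $k$ modulo $P$ and an integer $K\geq K_1$. Let $\Gamma^v_{k,K}(S,S')$ be the
event that for some integer $k'\equiv k$,
\[
h\leq k'\ \text{ on }v+S,\qquad h\geq k'+K\ \text{ on }v+S'.
\]
Such a $k'$ lies in the range of $h$ on $v+[-2w,2w]^d$, an interval of length less
than $P$. So $k'$ is determined by $h$, $v$ and $k$, whatever $S$ and $S'$ are. Say
that $(S,S')$ \emph{has price} $\kappa$ if
\[
\mu\Big(\bigcap_{v\in V}\Gamma^v_{k_v,K_v}(S,S')\Big)
\leq\exp\Big(-\kappa\sum_{v\in V}K_v\Big)
\]
for every finite $V\subset P\Z^d$ and all choices of $k_v$ and $K_v\geq K_1$. A
price remains valid when $S$ and $S'$ are enlarged.

\emph{Step 1: closed shells.} For $w<b\leq2w$, the shells $S=\{\|x\|_\infty=b\}$ and
$S'=\{\|x\|_\infty=w\}$ have price $cw^{1/6}$. To see this, condition on the heights
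outside the interiors of the disjoint cubes $v+[-b,b]^d$. The interiors become
independent, so we may look at $v=0$ alone. Let $s=\max_Sh$. The event requires
$h\geq s+K$ on $S'$, an increasing condition. Let $s'\in\{s+1,s+2\}$ be even, and
let $\Lambda$ be the set of even vertices with $\|x\|_\infty<b$. A sample of
$\mu_\Lambda$ raised by $s'$ is at least $s$ on $S$. By (M1) the conditional
probability is thus at most
\[
\mu_\Lambda(h\geq K-2\text{ on }S')\leq\mu_\Lambda(D_{K-2}(w)),
\]
and lemma~\ref{bubble} applies.

\emph{Step 2: one fold.} Suppose that $S$ and $S'$ lie on the same closed side of a
mirror with reflection $\theta$, and that $\tilde S=S\cup\theta S$ and
$\tilde S'=S'\cup\theta S'$ lie in $[-2w,2w]^d$. We claim that if
$(\tilde S,\tilde S')$ has price $\kappa$ then $(S,S')$ has price $\kappa/2$.

Choose the sign of the root so that $n\leq\ell\leq n+P$ on $S\cup S'$, where $H_n$
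is the mirror. Let $V_j=\{v\in V:\ell(v)=jP\}$ and let $E_j$ be the intersection of
the events $\Gamma^v_{k_v,K_v}(S,S')$ over $v\in V_j$. For such $v$ we have
$\sigma_j(v+x)=v+\theta x$. By the uniqueness of $k'$,
\[
E_j\cap\sigma_jE_j=\bigcap_{v\in V_j}\Gamma^v_{k_v,K_v}(\tilde S,\tilde S').
\]
The sets $V_j+iP\alpha$, $i\geq0$, are disjoint subsets of $P\Z^d$. So
lemma~\ref{chess} applies with $\rho_j=\exp(-\frac\kappa2\sum_{V_j}K_v)$, proving the
claim.

\emph{Step 3: from two faces to two shells.} (Filling a set by a sequence of
reflections is in the spirit of \cite{CL}.) Put $L=w/u$ and start with
\[
S=\{b\}\times[0,u]^{d-1},\qquad S'=\{w\}\times[0,u]^{d-1},\qquad w<b\leq2w .
\]
Doubling repeatedly in each of the last $d-1$ directions, we reach the faces
$\{r\}\times[0,2w]^{d-1}$, $r\in\{w,b\}$, after $(d-1)\log_2(2L)$ folds. These are
the case $j=1$ of the sets
\[
S_j(r)=\{x\in[0,2w]^d:\max(x_1,\dots,x_j)=r\}.
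\]
For $j\geq2$, the set $S_j(r)$ is the union of $S_{j-1}(r)\cap\{x_1\geq x_j\}$ and
its image in the mirror $\{x_1=x_j\}$. Hence $d-1$ diagonal folds, each preceded by
discarding points, lead to $S_d(r)$. Finally $d$ folds in the coordinate
hyperplanes turn $S_d(r)$ into the shell $\{\|x\|_\infty=r\}$. By steps 1 and 2, the
original pair of faces has price
\[
\kappa=cL^{1-d}w^{1/6}.
\]

\emph{Step 4: exponential moments.} Fix distinct aligned $u$-cubes $Q,Q'$, shifted
by at most $w$. For $v\in P\Z^d$ let
\[
g_v=\Big(\min_{v+Q'}h-\max_{v+Q}h\Big)_+\leq w .
\]
A symmetry of $\mu$ takes corresponding faces of $Q$ and $Q'$ to a pair as in step 3.
Summing over residues, the probability that $g_v=K_v\geq K_1$ for all $v\in V$ is
therefore at most $P^{|V|}\exp(-\kappa\sum K_v)$. Use
\[
e^{\kappa(g_v-K_1)_+}\leq1+\sum_{K_1\leq K\leq w}e^{\kappa K}1_{\{g_v=K\}}
\]
and expand the product over $v$. We get
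\begin{equation}\label{class}
\mu\Big(\exp\Big(\kappa\sum_{v\in V}(g_v-K_1)_+\Big)\Big)\leq(1+wP)^{|V|}\leq w^{3|V|}.
\end{equation}
Now $(G_u(B)-K_1)_+$ is at most a sum of terms $(g-K_1)_+$, one for each ordered pair
of cubes in its definition. Sort these terms, over all $B\in\mathcal B$, by the
position of $B$ modulo $P$ and the position of the pair relative to $B$. There are
at most $CL^{d+1}$ classes. Each has at most $|\mathcal B|$ terms and satisfies
(\ref{class}). H\"older's inequality over the classes proves the lemma for
$\lambda\leq\kappa/(CL^{d+1})$.
\end{proof}

\subsection{Flat cubes}

A gap can only be seen between cubes on which $h$ is nearly constant. We now show
that most cubes are of this kind. Write $\osc Q=\max_Qh-\min_Qh$.

\begin{lemm}\label{flat}
For every $\eps>0$, every large enough $u$ and every finite set $\mathcal Q$ of
$u$-cubes,
\[
\mu\Big(\sum_{Q\in\mathcal Q}\osc Q>u^\eps|\mathcal Q|\Big)\leq e^{-|\mathcal Q|}.
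\]
\end{lemm}

\begin{proof}
Choose a power of two $M$ with $M^{\eps/2}\geq2d+2$. Then choose a power of two
$u_*\geq w_0$ with $c_0M^{-2d}u_*^{1/6}\geq1$, and put
$A=\max(e^{dMu_*},e^{K_1}M^d)$. We show by induction that for all $u\geq u_*$ and
all $\mathcal Q$,
\begin{equation}\label{ind}
\mu\Big(\exp\Big(u^{-\eps/2}\sum_{Q\in\mathcal Q}\osc Q\Big)\Big)\leq(Au^3)^{|\mathcal Q|}.
\end{equation}
The lemma then follows from Markov's inequality. For $u<Mu_*$, (\ref{ind}) holds
because $\osc Q\leq du$.

Assume (\ref{ind}) for $u$ and let $w=Mu$. Any two $u$-cubes in a $w$-cube $B$ are
joined by a chain of at most $d+1$ such cubes, consecutive ones aligned. Hence
\[
\osc B\leq d\,G_u(B)+(d+1)\max_{Q\subset B}\osc Q .
\]
The point is that the factor $d+1$ does not depend on $M$. Put
$\lambda=u^{-\eps/2}\leq1$, so that $(2d+2)w^{-\eps/2}\leq\lambda$. By
Cauchy--Schwarz, the left side of (\ref{ind}) for a set $\mathcal B$ of $w$-cubes is
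at most
\[
\mu\Big(\exp\Big(\lambda\sum_{B}G_u(B)\Big)\Big)^{1/2}\
\mu\Big(\exp\Big(\lambda\sum_{B}\max_{Q\subset B}\osc Q\Big)\Big)^{1/2}.
\]
The first expectation is at most $(e^{K_1}w^3)^{|\mathcal B|}$ by lemma~\ref{gaps}.
The second is at most $(M^dAu^3)^{|\mathcal B|}$, by summing over the choice of one
$u$-cube in each $B$. So the displayed product is at most $(Aw^3)^{|\mathcal B|}$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{input}(c)]
Let $L$ be the power of two with $w^{1/(24d)}\leq L<2w^{1/(24d)}$, and let $u=w/L$.
Suppose that $x$ lies in a $u$-cube $Q$ contained in a $w$-cube $B$. Then
\[
|h(x+we_i)-h(x)|\leq G_u(B)+\osc Q+\osc(Q+we_i).
\]
Average over $x$ in a block and sum over pairs of adjacent blocks. This gives
\[
I(w,n)\leq d\sum_BG_u(B)+2dL^{-d}\sum_Q\osc Q,
\]
where the sums run over the $n^d$ $w$-cubes and the $(nL)^d$ $u$-cubes in
$[0,nw]^d$.

Lemma~\ref{gaps} allows $\lambda=c_04^{-d}w^{1/12}$. So the first sum exceeds
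$(K_1+1)n^d$ with probability at most $\exp(-n^d(\lambda-3\log w))$. By
lemma~\ref{flat}, the second exceeds $u^\eps(nL)^d$ with probability at most
$\exp(-n^dL^d)$. For large $w$ both probabilities are at most $\exp(-n^dw^{1/24})$.
Outside the two events,
\[
I(w,n)\leq\big(d(K_1+1)+2dL^{-\eps}w^\eps\big)n^d\leq w^\eps n^d
\]
for large $w$.
\end{proof}

\section{Applications}\label{app}

\subsection{The maximum in a box}

Let $\Lambda_n$ be the set of even vertices in $[-n,n]^d$. The lower bound below is
that of \cite{BYY}. The upper bound was proved in \cite{Pe} for large $d$.

\begin{coro}\label{max}
For every $d\geq3$,
\[
\mu_{\Lambda_n}\Big(c(\log n)^{1/d}\leq\max_x|h(x)|\leq C(\log n)^{1/d}\Big)\to1 .
\]
\end{coro}

\begin{proof}
The upper bound is theorem~\ref{main} and a union bound. For the lower bound let $t$
be the largest even integer with $2^{(2t)^d}\leq n$. The box contains at least
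$c(n/t)^d$ balls of radius $t$ whose centres are even and at mutual distance more
than $2t$. Pin all even vertices except those at distance less than $t$ from a
centre. By (M2) this can only lower $|h|$. The balls are now independent, and by
(\ref{pyramid}) each contains a vertex with $|h|\geq t$ with probability at least
$1/n$.
\end{proof}

The same union bound gives $\max|h|\leq C(\log|\Lambda|)^{1/d}$ with high
probability in any large domain, whatever its shape.

\subsection{Lipschitz functions}

Let $V\subset\Z^d$ be finite. Choose $f$ uniformly among the functions $\Z^d\to\Z$
which vanish off $V$ and change by at most one along each edge.

\begin{coro}
For every $d\geq3$ we have $\P(|f(x)|\geq t)\leq Ce^{-ct^d}$. If $V=[-n,n]^d$, then
$\max|f|$ lies between $c(\log n)^{1/d}$ and $C(\log n)^{1/d}$ with probability
tending to one.
\end{coro}

\begin{proof}
The proof of theorem~\ref{main} applies to height functions on the product graph
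$\Z^d\times\{0,1\}$, with reflections acting on the first factor. Read each cube,
face, shell and mirror as its product with $\{0,1\}$, and use $h(x,0)$ in $X_x$ and
in the block averages. The only change is that the deterministic bounds on
oscillations grow by one.

By an observation of Yadin, see \cite{Pe}, the map
$f'(x)=\max(h(x,0),h(x,1))$ is a bijection from these height functions to the
integer-valued Lipschitz functions on $\Z^d$. Pinning the even vertex above $x$
means that $f'(x)\in\{0,1\}$. Do so for all $x\notin V$. Then $f'$ stochastically
dominates $f$, by monotonicity in the boundary values. This bounds the upper tail of
$f$, and the lower tail follows by symmetry. A union bound controls the maximum from
above.

For the lower bound, condition on $f$ outside a ball $\{|y-x|_1<t\}\subset V$. Either
$|f|\geq t/2$ somewhere on the sphere $|y-x|_1=t$, or the maximal extension is at
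least $t/2$ at $x$. This extension has probability at least $3^{-(2t)^d}$. Conclude
with many disjoint balls as in corollary~\ref{max}.
\end{proof}

\section{A Conjecture}

The exponent $1/6$ in lemma~\ref{bubble} was enough because the level set argument
needs only some positive power. We expect the true price of a bubble to be
proportional to its area.

\begin{conj}\label{area}
For every $d\geq3$ there are $K$ and $c>0$ such that for all finite $\Lambda$ and all
large $w$,
\[
\mu_\Lambda(D_K(w))\leq\exp(-cw^{d-1}).
\]
\end{conj}

This would give another proof of theorem~\ref{main}, by multiplying the prices of
the nested level surfaces around a high vertex. Our argument does not give it, since
nothing above distinguishes an integer-valued surface from a real-valued one at
large scales, and for the latter the price should be of order $w^{d-2}$.

We also do not treat the torus with a single pinned vertex. There a diagonal
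hyperplane does not separate the graph, and (M2) points the wrong way.

\end{document}
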